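# Kazhdan's isomorphism with optimal closeness for all reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ and $F'$ be $\ell$-close local fields of any residue characteristic $p$, and let $G$ be a connected reductive $F$-group with transfer $G'$. We prove that $G(F)$ and $G'(F')$ have the same integral Hecke algebras at every Moy–Prasad level $r\le\rho$, and equivalent categories of representations of depth $<\rho$. Here $\rho=\ell$ if $G$ is tamely ramified, and in general $\rho$ is given by the Herbrand function of a splitting field. This extends Kazhdan's conjecture on the required closeness from split groups to all groups. It also gives Mishra's block-by-block equivalence for every $p$, with an explicit bound.

## 1. Introduction

Let $F$ be a non-archimedean local field of residue characteristic $p$, with valuation $v$ normalised by $v(F^\times)=\mathbb Z$. A local field $F'$ is *$\ell$-close* to $F$ if $\mathcal O_F/\mathfrak p_F^\ell\cong\mathcal O_{F'}/\mathfrak p_{F'}^\ell$. We fix an isomorphism of Deligne's triples $(\mathcal O/\mathfrak p^\ell,\mathfrak p/\mathfrak p^{\ell+1},\epsilon)$. It identifies the absolute Galois groups modulo the ramification groups $I_F^\ell$ and $I_{F'}^\ell$ [De].

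If $I_F^\ell$ acts trivially on the based root datum of a connected reductive $F$-group $G$, then $G$ has a transfer $G'$ over $F'$ [G2]. We recall it in §4.

### Known results

* For split $G$ and congruence level $m$, Kazhdan [Ka] proved that the Hecke algebras of $G(F)$ and $G'(F')$ are isomorphic for $\ell\gg m$. He conjectured that $\ell=m$ suffices. Ganapathy [G1] proved this for split groups, following Lemaire [Le] for $\mathrm{GL}_n$.
* For general $G$, Ganapathy [G3] obtained the isomorphism for congruence subgroups of special parahorics; see [Dh] for other coefficients. Her $\ell$ depends on an unspecified finite presentation of the Hecke algebra. This is the form used in recent applications [Kr]. An approach through Tits groups is developed in [GH, G4], but these groups need not exist in wildly ramified cases.
* For tori, Aubert and Varma [AV], using Chai–Yu [CY], obtain isomorphisms at level $m$ when $m+3h\le\rho$. Here $\rho$ is defined in (1.1) and $h$ is the Chai–Yu constant. They can drop $h$ for weakly induced tori.
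* Mishra [Mi, §7] states an equivalence between corresponding Bernstein blocks. He assumes that $p$ is odd and not a torsion prime, and his argument uses Yu's construction. His $\ell$ is unspecified and depends on the block.

### New results

Let $E/F$ be a finite Galois extension with $\mathrm{Gal}(E/F)^\ell=1$ that splits the quasi-split inner form of $G$. Such an $E$ exists whenever $G'$ is defined. With $e=e(E/F)$, put

$$\rho=\frac{\psi_{E/F}(\ell)}{e}=\ell+1-\frac1e-v(\mathfrak D_{E/F}).\tag{1.1}$$

Here $\psi_{E/F}=\varphi_{E/F}^{-1}$ is the Herbrand function and $\mathfrak D_{E/F}$ is the different; see [De, A.6] for the equality. Thus $r\le\rho$ means $\varphi_{E/F}(er)\le\ell$, and $\rho=\ell$ if $E/F$ is tame.

The reduced buildings of $G(F)$ and $G'(F')$ have a common apartment $\mathcal A$. For $x\in\mathcal A$, let $P_x$ be the full stabiliser of $x$ in $G(F)$, and let $G(F)_{x,r}$ be the Moy–Prasad groups. Primes denote the corresponding objects over $F'$.

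**Theorem 1.** For every $x\in\mathcal A$ there are open subgroups $J_x\subset G(F)_{x,\rho}$ and $J'_x\subset G'(F')_{x,\rho}$, normal in $P_x$ and $P_x'$, and an isomorphism $\theta_x:P_x/J_x\to P'_x/J'_x$ with the following properties.

(a) For every real $r$ with $0\le r\le\rho$, $\theta_x$ matches $G(F)_{x,r}$ with $G'(F')_{x,r}$.

(b) Let $Q$ be a compact group with $J_x\subset Q\subset P_x$, and let $Q'$ correspond to it. There is a bijection $Q\backslash G(F)/Q\to Q'\backslash G'(F')/Q'$, compatible with inversion, that induces a ring isomorphism
$$\mathcal H_{\mathbb Z}(G(F),Q)\cong\mathcal H_{\mathbb Z}(G'(F'),Q').$$

(c) If $\tau$ is a finite-dimensional complex representation of $Q/J_x$ and $\tau'$ is its transport, there is a support-preserving isomorphism $\mathcal H(G(F),\tau)\cong\mathcal H(G'(F'),\tau')$.

In particular, Kazhdan's value $\ell=m$ works for every tamely ramified group, at every point of the building.

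For a commutative $\mathbb Z[1/p]$-algebra $R$, let $\mathrm{Rep}^{\le s}_R(G(F))$ be the category of smooth representations generated by their $G(F)_{x,s+}$-fixed vectors, $x\in\mathcal A$.

**Theorem 2.** For $0\le s<\rho$ there is an equivalence
$$\mathrm{Rep}^{\le s}_R(G(F))\simeq\mathrm{Rep}^{\le s}_R(G'(F')).$$
These equivalences are compatible with lowering $s$ and commute with Jacquet functors. For $R=\mathbb C$, both sides are products of Bernstein blocks. The block $[M,\tau]$ is carried onto $[M',\tau']$, where $\tau'$ is the transfer of the supercuspidal representation $\tau$.

Suppose $F$ has characteristic $p$, and let $E$ split the quasi-split inner form of $G$. Take any $\ell>\varphi_{E/F}(es)$ with $\mathrm{Gal}(E/F)^\ell=1$. Then all blocks of depth $\le s$ transfer simultaneously to every $p$-adic field with the same residue field and absolute ramification index at least $\ell$.

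Block equivalences with unspecified $\ell$ can also be extracted from [G3]. What is new is the explicit bound for all groups, together with the compatibilities above in the whole range. Section 7 shows that the bound cannot be improved in general. Section 8 shows that the depth-preservation theorem for tori in [Mi, §4] is false as stated, and gives a valid replacement. We use no result of [Mi].

**Filtrations.** We use the standard Moy–Prasad filtration on tori. It equals the minimal congruent filtration used in [AV, Mi] for weakly induced tori, which covers tame, simply connected and adjoint $G$. In general the minimal congruent groups of level $r\le\rho$ contain $J_x$, so Theorem 1(b) applies to them. We do not prove that $Q'$ is then the minimal congruent group over $F'$.

**Method.** We construct groups of congruent pairs $(g,g')$ over the maximal unramified extension and descend them. We then compare the Hecke bimodules for all pairs of points of $\mathcal A$ at once. Multiplicativity reduces to the case of two nearby points, so no presentation of a Hecke algebra is needed.

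## 2. Matched scalars

A bold letter denotes a pair, as in $\mathbf z=(z,z')$, or a set of pairs. All constructions are symmetric in $F$ and $F'$, and we prove only one of two symmetric statements.

Let $K$ be the completed maximal unramified extension of $F$. Put $\tilde K=EK$, $I=\mathrm{Gal}(\tilde K/K)$ and $\Gamma=\mathrm{Gal}(EF^{\rm ur}/F)$. Deligne's theory identifies $I$ and $\Gamma$ with their primed versions. It also gives the following ([De, §§1.3, 2.8, 3.4]; see [AV, §2]).

**(D1)** For each field $K\subset L\subset\tilde K$, the triples of $L$ and $L'$ at level $\psi_{L/K}(\ell)$ are canonically isomorphic. These isomorphisms are compatible with inclusions and with $\Gamma$.

**(D2)** The construction is transitive. Let $L_2\subset L$ be two such fields, put $\ell_2=\psi_{L_2/K}(\ell)$, and let $\varpi$ be a uniformiser of $L$. There is a corresponding uniformiser $\varpi'$ of $L'$ such that the non-leading coefficients of the Eisenstein polynomials of $\varpi$ and $\varpi'$ correspond in $\mathfrak p_{L_2}/\mathfrak p_{L_2}^{\ell_2+1}$.

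Let $\mathbf O\subset\mathcal O_{\tilde K}\times\mathcal O_{\tilde K'}$ be the ring of pairs that agree modulo $\mathfrak p^{e\rho}$. Let $\boldsymbol\Pi$ be a pair of corresponding uniformisers. Define
$$\mathbf C=\boldsymbol\Pi^{\mathbb Z}\mathbf O^\times,\qquad \mathbf O_s=\boldsymbol\Pi^{\lceil es\rceil}\mathbf O\quad(s\in\mathbb R).$$
These sets are $\Gamma$-stable. We call the elements of $\mathbf C\cup\{0\}$ *matched*. By (D1), each element of $L$ is matched with an element of $L'$. The following properties are immediate.

* $\mathbf O_s\mathbf O_t\subset\mathbf O_{s+t}$, and $\mathbf O_t\subset\mathbf O_s$ for $t\ge s$.
* A pair $\mathbf z$ with $v(z)=s$ is matched if and only if it lies in $\mathbf O_s$.
* $(z,0)\in\mathbf O_s$ if and only if $v(z)\ge s+\rho$.
* If $\mathbf z\in\mathbf O_s$ and $r\le\rho$, then $v(z)\ge s+r$ if and only if $v(z')\ge s+r$.

The next lemma handles ramified odd unitary groups, including the case $p=2$.

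**Lemma 2.1.** Let $L/L_2$ be a quadratic extension inside $\tilde K/K$. There are pairs $\boldsymbol\eta,\boldsymbol\omega\in\mathbf C\cap(L\times L')$ such that $\eta,\eta'$ have trace $0$ and $\omega,\omega'$ have trace $1$. Moreover, $\omega$ and $\omega'$ have the largest valuation among elements of trace $1$.

*Proof.* Take $\boldsymbol\varpi$ as in (D2). Put
$$\mathbf c=\boldsymbol\varpi+\bar{\boldsymbol\varpi},\qquad \boldsymbol\eta=2\boldsymbol\varpi-\mathbf c,\qquad \nu=v(\varpi),\qquad d=v(\eta).$$
Then $d$ is the valuation of the different of $L/L_2$. When finite, $v(2\varpi)$ is an odd multiple of $\nu$ and $v(c)$ is an even multiple. So $d=\min(v(2\varpi),v(c))$. Formula (1.1) for $L/L_2$ gives
$$\rho\le\nu\,\psi_{L/L_2}(\ell_2)=(2\ell_2+1)\nu-d.$$

Choose $c'',k''\in L_2'$ matched at level $\ell_2$ with $c,2\in L_2$. Then $v(c'-c'')\ge(2\ell_2+2)\nu$ and $v(2\varpi'-k''\varpi')\ge(2\ell_2+1)\nu$. Both bounds are at least $d+\rho$. Hence $\mathbf c$, $2\boldsymbol\varpi$ and $\boldsymbol\eta$ lie in $\mathbf O_d$. In particular $\boldsymbol\eta$ is matched, and $v(\eta')=d$.

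One of $\mathbf c$ and $2\boldsymbol\varpi$ has first coordinate of valuation $d$, and is therefore matched. Let $\boldsymbol\omega$ be $\boldsymbol\varpi$ divided by that pair. Both coordinates have trace $1$ and valuation $\nu-d$. An element of larger valuation lies in $\mathfrak p_{L_2}\mathfrak D_{L/L_2}^{-1}$, so its trace is not a unit. ∎

## 3. Congruent pairs over $K$

A subgroup $\mathbf B\subset B\times B'$ is a *correspondence with kernels $D,D'$* if both projections are onto, $\mathbf B\cap(B\times1)=D\times1$, and $\mathbf B\cap(1\times B')=1\times D'$. By Goursat's lemma, it induces an isomorphism $B/D\cong B'/D'$.

Let $H$ be the pinned split $\mathbb Z$-group with the based root datum of $G$. Write $X$ for its cocharacter lattice, $u_\alpha$ for its root homomorphisms, and $n_w\in H(\mathbb Z)$ for the Tits lift of $w$ in the Weyl group $W$.

The group $\Gamma$ acts on $H(\tilde K)$ semilinearly, through pinned automorphisms. We have $G(K)=H(\tilde K)^I$ and $G'(K')=H(\tilde K')^I$. Let $T$ be the maximal torus of $G_K$ given by the pinning, and let $\breve N$ be its normaliser in $G(K)$. Let $\pi:G_{\rm sc}\to G$ be the natural map.

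The reduced apartment for both groups is $\breve{\mathcal A}=(X_{\rm sc}\otimes\mathbb R)^I$. An element $tn_w$ acts by $x\mapsto wx+\nu(t)$, where $\alpha(\nu(t))=-v(\alpha(t))$. The relative roots are the restrictions of the absolute roots to $\breve{\mathcal A}$.

### 3.1. The normaliser

Write $\mathrm{Nm}$ for the norm from $T(\tilde K)=X\otimes\tilde K^\times$ to $T(K)$. Recall that
$$T(K)_0=\mathrm{Nm}(X\otimes\mathcal O_{\tilde K}^\times),\qquad T(K)_r=\{t\in T(K)_0: v(\chi(t)-1)\ge r\text{ for all }\chi\in X^*(T)\}.$$
Define two subgroups of $T(K)_\rho$:
$$T^\flat=\mathrm{Nm}\big(X\otimes(1+\mathfrak p_{\tilde K}^{e\rho})\big),\qquad T^\natural=T^\flat\,\pi(T_{\rm sc}(K)_\rho).$$
They are open in $T(K)$, because the norm is a smooth morphism of tori. Define also
$$\mathbf N^\sharp=\{\mathbf t\,n_w:\mathbf t\in(X\otimes\mathbf C)^I,\ w\in W^I\},\qquad \breve{\mathbf N}=\pi(\mathbf N^\sharp_{\rm sc})\,\mathrm{Nm}(X\otimes\mathbf C)\subset\mathbf N^\sharp.$$
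These are groups, since $(-1,-1)\in\mathbf C$. The two coordinates of an element of $\mathbf N^\sharp$ act identically on $\breve{\mathcal A}$.

**Lemma 3.1.** $\breve{\mathbf N}$ is a correspondence between $\breve N$ and $\breve N'$ with kernels $T^\natural,T'^\natural$.

*Proof.* The use of norms here follows [AV]. The $I$-module $\tilde K^\times$ is cohomologically trivial, and hence so is $X\otimes\tilde K^\times$ [Se, IX §5, X §7]. The vanishing of $\hat H^0$ says that $\mathrm{Nm}$ is onto. So both projections are onto.

Suppose $\mathbf z\in X\otimes\mathbf C$ and $\mathrm{Nm}(z')=1$. The vanishing of $\hat H^{-1}$ gives $z'=\prod_{\gamma\in I}\gamma(z'_\gamma)/z'_\gamma$. Lift each $z'_\gamma$ to $X\otimes\mathbf C$ and divide $\mathbf z$ by the resulting product. This leaves $\mathrm{Nm}(\mathbf z)$ unchanged and makes $z'=1$. Hence $\mathrm{Nm}(z)\in T^\flat$.

Now let $(t,1)\in\breve{\mathbf N}$. It has the form $\pi(\mathbf s)\mathrm{Nm}(\mathbf z)$ with $\mathbf s\in(X_{\rm sc}\otimes\mathbf C)^I$. Choose $\mathbf z_1\in X_{\rm sc}\otimes\mathbf C$ with $\mathrm{Nm}(z_1')=s'$. Then $\mathbf s=(s_1,1)\mathrm{Nm}(\mathbf z_1)$. We have $s_1\in T_{\rm sc}(K)_\rho$, because $T_{\rm sc}$ is induced and so its bounded elements lie in $T_{\rm sc}(K)_0$. The previous paragraph, applied to $\pi(\mathbf z_1)\mathbf z$, gives $t\in T^\natural$. The reverse inclusion is clear. ∎

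In particular $G_K$ and $G'_{K'}$ have the same affine Weyl group, and so the same alcoves in $\breve{\mathcal A}$.

### 3.2. Root groups

Let $a$ be a non-divisible relative root, and let $L$ be the field of definition of an absolute root over $a$. We recall $U_a(K)$ and its filtration for $r\ge0$ from [BT2, §§4.1–4.2]. All signs below are independent of the field.

*If $2a$ is not a root,* the elements of $U_a(K)$ are parametrised by $z\in L$. Their absolute coordinates are the conjugates of $z$, up to sign. The group $U_{a,x,r}$ is defined by $v(z)\ge r-a(x)$.

*If $2a$ is a root,* then $L$ is quadratic over a subfield $L_2$. The elements are the $(z_1,z_2)\in L^2$ with $z_2+\bar z_2=z_1\bar z_1$. Up to sign, their coordinates over $a$ are conjugates of $z_1$, and those over $2a$ are conjugates of $z_2$. The group $U_{a,x,r}$ is generated by the elements with $v(z_2)\ge2(r-a(x))$ and the elements $(0,z_2)$ with $v(z_2)\ge r-2a(x)$.

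In the second case put $\delta_\alpha=-v(\omega)/2\ge0$ for the roots $\alpha$ over $a$, with $\omega$ as in Lemma 2.1. For all other absolute roots, including those over $2a$, put $\delta_\alpha=0$. These numbers are invariant under $\Gamma$ and $W^I$, and they are the same for $G'$. In both cases,
$$U_{a,x,r}=U_a(K)\cap\prod_\alpha u_\alpha\big(\{z:v(z)\ge r+\delta_\alpha-\alpha(x)\}\big),\tag{3.1}$$
where $\alpha$ runs over the roots over $a$ or $2a$.

To check this in the second case, note that $v(z_2)\le2v(z_1)+v(\omega)$ by the maximality of $v(\omega)$. This gives "$\subset$". The factorisation $(z_1,z_2)=(z_1,\omega z_1\bar z_1)(0,z_2-\omega z_1\bar z_1)$ gives "$\supset$".

Define
$$\mathbf U_{a,x}=\big(U_a(K)\times U'_a(K')\big)\cap\prod_\alpha u_\alpha(\mathbf O_{\delta_\alpha-\alpha(x)}).$$
By the commutator relations, the product is a group and does not depend on the order of its factors. The group $\mathbf U_{a,x}$ increases with $a(x)$. Conjugation by $\mathbf n=\mathbf tn_w$, in $\mathbf N^\sharp$ or in $\mathbf N^\sharp_{\rm ad}$, carries it to $\mathbf U_{wa,nx}$.

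**Lemma 3.2.** $\mathbf U_{a,x}$ is a correspondence between $U_{a,x,0}$ and $U'_{a,x,0}$ with kernels $U_{a,x,\rho},U'_{a,x,\rho}$. It matches $U_{a,x,r}$ with $U'_{a,x,r}$ for $0\le r\le\rho$.

*Proof.* By (3.1) and §2, only surjectivity needs proof. In the first case, match $z$ with an element of $L'$.

In the second case, write $z_2=\omega z_1\bar z_1+k\eta$ with $k\in L_2$. Both summands have valuation at least $-2a(x)$. Choose $z_1'\in L'$ and $k'\in L_2'$ matched with $z_1$ and $k$. Put $z_2'=\omega'z'_1\bar z'_1+k'\eta'$. Then $(z_1',z_2')\in U'_a(K')$ and $\mathbf z_2\in\mathbf O_{-2a(x)}$, as required. ∎

### 3.3. Stabilisers

The group $G(K)_{x,r}$ is generated by $T(K)_r$ and the $U_{a,x,r}$. For a finite non-empty set $\Omega\subset\breve{\mathcal A}$, let $\breve P_\Omega$ be its pointwise stabiliser in $G(K)$. We use two standard facts ([BT1, §§6.4, 7.1, 7.4], [KP, Chapter 7]).

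**(B1)** $\breve P_\Omega$ is generated by $\breve N\cap\breve P_\Omega$ and the groups $\bigcap_{x\in\Omega}U_{a,x,0}$.

**(B2)** For $r>0$, multiplication $\prod_{a>0}U_{a,x,r}\times T(K)_r\times\prod_{a<0}U_{a,x,r}\to G(K)_{x,r}$ is bijective. This holds for any positive system and any order within the two products.

Put
$$\breve J_x=\pi(G_{\rm sc}(K)_{x,\rho})\,T^\flat.$$
This is an open subgroup of $G(K)_{x,\rho}$. It satisfies (B2) with $r=\rho$ and with $T^\natural$ as the middle factor.

Regard the root groups as subgroups of $G_{\rm sc}$, and let $\mathbf U_x$ be generated by all the $\mathbf U_{a,x}$. A subscript $x$ on a normaliser denotes the stabiliser of $x$.

**Lemma 3.3.** If $(h,1)\in\mathbf U_x\mathbf N^\sharp_{{\rm sc},x}$, then $h\in G_{\rm sc}(K)_{x,\rho}$.

*Proof.* We first shift the point $x$. A root with $\delta_\alpha\ne0$ lies in a component of type $A_{2k}$ whose stabiliser in $I$ acts non-trivially on it. Index the roots of this component as $\alpha_{ij}$ with $-k\le i,j\le k$. The relevant roots are those with $i=0$ or $j=0$, and they share one value $\delta$. Take the real coweight given by the diagonal matrix with entry $\delta$ in position $0$ and zeros elsewhere.

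Let $\xi$ be the sum of these coweights over all such components. Then $W^I$ fixes $\xi$. Also $\alpha(\xi)=\pm\delta_\alpha$ for all $\alpha$, and both signs occur over each relative root. Put $y=x+\xi$.

Grade the coordinate ring $\mathbb Z[H_{\rm sc}]=\bigoplus_\mu A_\mu$ by the conjugation action of the torus, so that $f(tgt^{-1})=\mu(t)f(g)$ for $f\in A_\mu$. Define
$$\mathbf S=\{\mathbf g\in H_{\rm sc}(\tilde K\times\tilde K'): f(\mathbf g)\in\mathbf O_{-\mu(y)}\text{ for all }\mu\text{ and all }f\in A_\mu\}.$$
Comultiplication, counit and antipode respect the grading, so $\mathbf S$ is a group. It contains both kinds of generators:

* For $f\in A_\mu$, the polynomial $f(u_\alpha(z))$ is zero or an integer multiple of $z^j$ with $\mu=j\alpha$. Since $\delta_\alpha-\alpha(x)\ge-\alpha(y)$, we get $\mathbf U_x\subset\mathbf S$.
* Write $f(tn_w)=\sum c_\chi\chi(t)$ with $c_\chi\in\mathbb Z$. If $c_\chi\neq0$, then $\mu=\chi-\chi\circ w$. If $\mathbf tn_w\in\mathbf N^\sharp_{\rm sc}$ fixes $x$, it fixes $y$. Then $\chi(\mathbf t)$ is a matched pair of valuation $-\chi(y-wy)=-\mu(y)$. So $\mathbf tn_w\in\mathbf S$.

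Hence $(h,1)\in\mathbf S$. Subtracting the value of $f$ at $(1,1)$ gives
$$v(f(h)-f(1))\ge\rho-\mu(y)\qquad(f\in A_\mu).\tag{3.2}$$

The big cell of $H_{\rm sc}$ is the non-vanishing locus of a function $D\in A_0$ with $D(1)=1$, namely a matrix coefficient of an extreme weight vector [St, Theorem 7]. By (3.2), $D(h)$ is a unit. So $h$ lies in the big cell.

The $\alpha$-coordinate on the big cell has the form $f/D^j$ with $f\in A_\alpha$. Each character of the torus component has this form with $f\in A_0$. By (3.2), the $\alpha$-coordinate of $h$ has valuation at least $\rho-\alpha(y)$. Likewise its torus component $t$ satisfies $v(\chi(t)-1)\ge\rho$ for all $\chi$.

By uniqueness, the components of $h$ in $T_{\rm sc}$ and in the relative root groups are $K$-rational. So $t\in T_{\rm sc}(K)_\rho$. The coordinates over a fixed relative root all have the same valuation, and one of the roots over it has $\alpha(\xi)=-\delta_\alpha$. This valuation is therefore at least $\rho+\delta_\alpha-\alpha(x)$. Now (3.1) finishes the proof. ∎

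Define the groups
$$\breve{\mathbf P}_x=\pi(\mathbf U_x)\,\breve{\mathbf N}_x,\qquad\breve{\mathbf P}_\Omega=\bigcap_{x\in\Omega}\breve{\mathbf P}_x,\qquad\breve J_\Omega=\bigcap_{x\in\Omega}\breve J_x.$$

**Proposition 3.4.** $\breve{\mathbf P}_\Omega$ is a correspondence between $\breve P_\Omega$ and $\breve P'_\Omega$ with kernels $\breve J_\Omega,\breve J'_\Omega$. For $0\le r\le\rho$, the correspondence $\breve{\mathbf P}_x$ matches $G(K)_{x,r}$ with $G'(K')_{x,r}$.

*Proof.* The generators in (B1) lift to $\breve{\mathbf P}_\Omega$ by Lemmas 3.1 and 3.2. For the root $a$, use a point of $\Omega$ where $a$ is smallest. So the projections are onto.

Suppose $\pi(\mathbf u)\mathbf n=(g,1)$ with $\mathbf u\in\mathbf U_x$ and $\mathbf n\in\breve{\mathbf N}_x$. Then $\pi(u')=n'^{-1}$, so $u'\in\breve N'_{{\rm sc},x}$. Choose $\mathbf m\in\mathbf N^\sharp_{{\rm sc},x}$ with $m'=u'$. Lemma 3.3 gives $um^{-1}\in G_{\rm sc}(K)_{x,\rho}$, and Lemma 3.1 gives $\pi(m)n\in T^\natural$. Hence $g\in\breve J_x$. Conversely, $\breve J_x\times1\subset\breve{\mathbf P}_x$ by Lemmas 3.1 and 3.2.

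For the last assertion it suffices to treat generators, since $\breve J_x\subset G(K)_{x,r}$. Lemma 3.2 handles the root groups. An element $t\in T(K)_r$ lifts to $\mathbf t\in\mathrm{Nm}(X\otimes\mathbf O^\times)$. Then $t'\in T'(K')_0$ and $\chi(\mathbf t)-1\in\mathbf O$ for all $\chi$. So $t'\in T'(K')_r$. ∎

## 4. Descent to $F$

Let $\sigma_0$ be the Frobenius of the quasi-split form. We may take the Frobenius of $G$ to be $\sigma=\mathrm{Int}(b)\sigma_0$, where $b\in\breve N_{\rm ad}$ and $\sigma$ stabilises an alcove of $\breve{\mathcal A}$ [G2, §5].

Lift $b$ to $\mathbf b\in\mathbf N^\sharp_{\rm ad}$. The transfer $G'$ is the $F'$-group with Frobenius $\mathrm{Int}(b')\sigma_0$, which we also denote by $\sigma$. It has the same Kottwitz invariant as $G$. Our constructions depend only on Deligne's identifications, $E$, the pinning and $\mathbf b$.

The map $\sigma$ preserves $\breve{\mathbf N}$ and carries $\breve{\mathbf P}_x$ to $\breve{\mathbf P}_{\sigma x}$. Removing a breve will mean taking $\sigma$-fixed points. This defines $\mathcal A$, $N$, $\mathbf N$, and, for $\Omega\subset\mathcal A$, the groups $P_\Omega$, $\mathbf P_\Omega$ and $J_\Omega$. By definition $G(F)_{x,r}=G(K)_{x,r}^\sigma$. So $J_x$ is an open subgroup of the pro-$p$ group $G(F)_{x,\rho}$.

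We need two more standard facts.

**(B3)** For finite non-empty $\Omega\subset\mathcal A$, the groups $T_{\rm sc}(K)_\rho$ and $\bigcap_{x\in\Omega}G_{\rm sc}(K)_{x,\rho}$ are the $\mathcal O_K$-points of smooth affine $\mathcal O_F$-group schemes with connected fibres ([Yu, §§4, 8], [KP, §8.5]). This uses that $T_{\rm sc}$ is induced over $K$.

**(B4)** $\mathcal A$ is an apartment of $G(F)$, and $N$ maps onto the Iwahori–Weyl group ([G2, §5], [Ri, Lemma 1.6]). Hence $G(F)=\mathcal I_1N\mathcal I_2$ for the Iwahori subgroups of any two alcoves of $\mathcal A$. Also, if $g\in G(F)$ maps a subset of $\mathcal A$ into $\mathcal A$, then $g$ agrees on that subset with an element of $N$ [BT1, §7.4].

**Proposition 4.1.** $\mathbf N$ projects onto $N$ and $N'$. For finite non-empty $\Omega\subset\mathcal A$, the group $\mathbf P_\Omega$ is a correspondence between $P_\Omega$ and $P'_\Omega$ with kernels $J_\Omega,J'_\Omega$.

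*Proof.* Call a group with a $\sigma$-action *acyclic* if $j\mapsto j^{-1}\sigma(j)$ is onto. This property passes to quotients and extensions.

The groups in (B3) are acyclic by Lang's theorem and completeness. The action of $\sigma$ on $T^\flat$ lifts to $X\otimes(1+\mathfrak p^{e\rho}_{\tilde K})$. On each graded piece of this complete group, the lift is a Frobenius-semilinear bijection of a finite-dimensional $\bar{\mathbb F}_p$-vector space. So $T^\flat$ is acyclic, again by Lang's theorem, and hence so is $T^\natural$.

By (B2) and uniqueness of big-cell coordinates,
$$\breve J_\Omega=\pi\Big(\bigcap_{x\in\Omega}G_{\rm sc}(K)_{x,\rho}\Big)T^\flat.$$
So $\breve J_\Omega$ is acyclic too.

Given $g\in P_\Omega$, choose $(g,g')\in\breve{\mathbf P}_\Omega$. Then $g'^{-1}\sigma(g')$ lies in $\breve J'_\Omega$, so it equals $j^{-1}\sigma(j)$ for some $j\in\breve J'_\Omega$. The pair $(g,g'j^{-1})$ lies in $\mathbf P_\Omega$. The same argument applies to $\mathbf N$. The kernels are the fixed points of those in Proposition 3.4. ∎

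The correspondence $\mathbf P_x$ defines $\theta_x$. Theorem 1(a) now follows from Proposition 3.4.

We record one consequence of (B2). Let $\lambda$ be a direction vector of $\mathcal A$. Let $M_\lambda U_\lambda$ be the associated parabolic $F$-subgroup: the roots of $M_\lambda$ vanish on $\lambda$, and those of $U_\lambda$ are positive on $\lambda$. By uniqueness, the factorisation (B2) descends to
$$J_y=(J_y\cap U_\lambda)(J_y\cap M_\lambda)(J_y\cap U_{-\lambda}).\tag{4.1}$$
As $y$ moves in the direction $\lambda$, the first factor grows, the second is constant, and the third shrinks. Taking $\lambda=z-x$ gives the familiar inclusion
$$J_y\subset J_zJ_x\qquad\text{for }y\in[x,z].\tag{4.2}$$
Both (4.1) and (4.2) also hold for the groups $G(F)_{y,s+}$.

## 5. Hecke algebras

For $x,y\in\mathcal A$ put $\mathbf G_{y,x}=\mathbf P_y\mathbf N\mathbf P_x$. Note that $\mathbf N_x\subset\mathbf P_x$, and that $\mathbf n\mathbf P_x\mathbf n^{-1}=\mathbf P_{nx}$ for $\mathbf n\in\mathbf N$. The next lemma extends Kazhdan's bijection of double cosets.

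**Lemma 5.1.** $\mathbf G_{y,x}$ induces a bijection $J_y\backslash G(F)/J_x\to J'_y\backslash G'(F')/J'_x$.

*Proof.* Both projections are onto, by (B4) and Proposition 4.1. We must show that two elements of $\mathbf G_{y,x}$ with the same unprimed double coset have the same primed one.

Translate by $\mathbf P_y$, $\mathbf P_x$ and $\mathbf N$, changing $x$ if necessary. We may then assume that one element is $(1,1)$ and the other is $(1,g')=\mathbf p\mathbf n\mathbf q$.

Since $pnq=1$, the element $p$ fixes $y$ and sends $nx$ to $x$. By (B4), some $\mathbf n_1\in\mathbf N$ does the same. Therefore $(1,g')=\mathbf p_1\mathbf q_1$, where
$$\mathbf p_1=\mathbf p\mathbf n_1^{-1}\in\mathbf P_y,\qquad\mathbf q_1=\mathbf n_1\mathbf n\mathbf q\in\mathbf P_x.$$
The element $p_1=q_1^{-1}$ lies in $P_y\cap P_x$. By Proposition 4.1 it lifts to some $\mathbf h\in\mathbf P_y\cap\mathbf P_x$. Then $\mathbf p_1\mathbf h^{-1}\in1\times J'_y$ and $\mathbf h\mathbf q_1\in1\times J'_x$. Hence $g'\in J'_yJ'_x$. ∎

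Let $\mathcal H$ be the convolution algebra of compactly supported $\mathbb Z[1/p]$-valued distributions on $G(F)$. Let $e_x\in\mathcal H$ be the Haar probability measure of $J_x$. The elements $e_yge_x$, one for each double coset, form a basis of $e_y\mathcal He_x$. Lemma 5.1 therefore gives linear isomorphisms
$$\kappa_{y,x}:e_y\mathcal He_x\to e'_y\mathcal H'e'_x,\qquad e_yge_x\mapsto e'_yg'e'_x\quad(\mathbf g\in\mathbf G_{y,x}).$$
By construction, for $\mathbf p\in\mathbf P_y$ and $\mathbf n\in\mathbf N$,
$$\kappa_{y,x}(pf)=p'\kappa_{y,x}(f),\qquad\kappa_{ny,x}(nf)=n'\kappa_{y,x}(f),\tag{5.1}$$
and similarly on the right.

**Proposition 5.2.** For $f_1\in e_z\mathcal He_y$ and $f\in e_y\mathcal He_x$, we have $\kappa_{z,x}(f_1f)=\kappa_{z,y}(f_1)\,\kappa_{y,x}(f)$.

*Proof.* We first prove
$$\kappa_{z,x}(e_zf)=e'_z\,\kappa_{y,x}(f).\tag{5.2}$$

*Step 1: nearby points.* Suppose that $y$ and $z$ lie in a common closed alcove, and that $|a(y-z)|\le\rho$ for all roots $a$. Then $J_y\subset P_z$ and $J_y'\subset P_z'$.

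By (B4) and Proposition 4.1, the module $e_y\mathcal He_x$ is spanned by the elements $p\,e_ye_{nx}\,nq$ with $\mathbf p\in\mathbf P_y\cap\mathbf P_z$, $\mathbf n\in\mathbf N$ and $\mathbf q\in\mathbf P_x$. Here $p$ commutes with $e_z$. By (5.1), it suffices to treat $f=e_ye_x$ for arbitrary $x$.

Each $k\in J_y$ lifts to some $\mathbf k\in\mathbf P_y\cap\mathbf P_z$, and then $k'\in J'_y$. By symmetry, $\theta_z$ maps $J_yJ_z/J_z$ onto $J'_yJ'_z/J'_z$. Now $e_ze_ye_x$ is the average of $e_zke_x$ over the finite $p$-group $J_yJ_z/J_z$. Its image under $\kappa_{z,x}$ is the average of $e'_z\theta_z(k)e'_x$, which is $e'_ze'_ye'_x$. This proves (5.2) for nearby points.

*Step 2: arbitrary points.* Subdivide $[y,z]$ by points $y=y_0,\dots,y_j=z$ so that Step 1 applies to consecutive points. By (4.2), $e_{y_j}\cdots e_{y_0}=e_ze_y$, and likewise over $F'$. Applying Step 1 $j$ times gives (5.2).

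*Step 3.* We may assume $f_1=e_zpnqe_y$ with $\mathbf p\in\mathbf P_z$, $\mathbf n\in\mathbf N$ and $\mathbf q\in\mathbf P_y$. Then $f_1f=p\,e_z(nqf)$. By (5.1) and (5.2), its image is $p'e'_zn'q'\kappa_{y,x}(f)=\kappa_{z,y}(f_1)\kappa_{y,x}(f)$. ∎

**Proof of Theorem 1(b), (c).** Extend scalars to $\mathbb Q$. The algebra isomorphism $\kappa_{x,x}$ sends the idempotent $e_Q$ of $Q$ to $e_{Q'}$. So it sends $e_Qge_Q$ to $e_{Q'}g'e_{Q'}$ for $\mathbf g\in\mathbf G_{x,x}$. This gives the bijection of double cosets. It respects inversion because $\mathbf G_{x,x}^{-1}=\mathbf G_{x,x}$.

The coefficient of $e_Q$ in $(e_Qge_Q)(e_Qg^{-1}e_Q)$ is $[QgQ:Q]^{-1}$. So these indices are preserved. The characteristic function of $QgQ$ is $[QgQ:Q]\,e_Qge_Q$, and (b) follows.

In particular, if $J_x$ and $J'_x$ have volume $1$, then $\kappa_{x,x}$ is transport of functions along the bijection of Lemma 5.1. That bijection is $\theta_x$-equivariant on both sides. Tensor with $\mathrm{End}(\tau)$ and restrict to the $Q$-bi-equivariant functions. This gives (c). ∎

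## 6. Proof of Theorem 2

Fix $0\le s<\rho$. For $x$ in the reduced building $\mathcal B$, put $Q_x=G(F)_{x,s+}$, and let $\varepsilon_x\in\mathcal H$ be its idempotent. The following Euler–Poincaré argument is due to Meyer–Solleveld [MS] and Bezrukavnikov–Kazhdan–Varshavsky [BKV]. We include it to cover our exact setting.

**Lemma 6.1.** For each closed ball $\Sigma\subset\mathcal B$, there is an integral linear combination $u$ of the $\varepsilon_y$, $y\in\Sigma$, such that $u\varepsilon_x=\varepsilon_x$ for all $x\in\Sigma$.

*Proof.* Cover $\Sigma$ by finitely many disjoint cells $c$. Choose each cell to be a relatively open convex polytope inside a facet, on which $\varepsilon_y$ has a constant value $\varepsilon_c$. Let $\chi$ be the compactly supported Euler characteristic, which is additive on semialgebraic sets. Put
$$u=\int_\Sigma\varepsilon_y\,d\chi(y)=\sum_c\chi(c\cap\Sigma)\,\varepsilon_c.$$

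Fix $x\in\Sigma$. Balls are convex, so for $y\in\Sigma\setminus\{x\}$ the points $y_1\in[x,y)$ close to $y$ lie in a single cell $c(y)$. For these points,
$$Q_y\subset Q_{y_1}\subset Q_yQ_x.$$
The first inclusion holds because $Q_y$ is defined by strict inequalities. The second is (4.2). Hence $\varepsilon_y\varepsilon_x=\varepsilon_{c(y)}\varepsilon_x$.

The set $Y_c=\{y:c(y)=c\}$ is a semialgebraic subset of $\bar c$. In an apartment containing $x$ and $c$, it meets each ray from $x$ in a half-open interval or not at all. So $\chi(Y_c)=0$. Therefore $u\varepsilon_x=\varepsilon_x+\sum_c\chi(Y_c)\varepsilon_c\varepsilon_x=\varepsilon_x$. ∎

### The equivalence

If $V\in\mathrm{Rep}_R^{\le s}(G(F))$, then $V=\sum_{x\in\mathcal B}\varepsilon_xV$. By Lemma 6.1, each $w\in V$ satisfies $w=uw$ for some ball. So $\mathrm{Rep}^{\le s}_R$ is closed under subrepresentations. It is clearly closed under quotients and direct sums.

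It is thus an abelian category with the finitely generated projective generators $\text{c-ind}_{Q_x}^{G(F)}R$, $x\in\mathcal A$. Let $\mathcal C$ be the $R$-linear category with object set $\mathcal A$ and $\mathrm{Hom}(x,y)=R\otimes\varepsilon_y\mathcal H\varepsilon_x$. By Morita theory, $V\mapsto(V^{Q_x})_x$ is an equivalence from $\mathrm{Rep}^{\le s}_R$ to $\mathcal C$-modules.

Theorem 1(a) gives $\kappa_{x,x}(\varepsilon_x)=\varepsilon'_x$. By Proposition 5.2, the maps $\kappa_{y,x}$ then give an isomorphism $\mathcal C\cong\mathcal C'$. This yields the equivalence $V\mapsto V'$. The idempotents for smaller $s$ also correspond, so it is compatible with lowering $s$.

### Jacquet functors

Let $M=M_\lambda$ and $U=U_\lambda$. Every parabolic $F$-subgroup is conjugate to some such $MU$. We first check that our constructions apply compatibly to $M$.

After conjugating by some $n_w$ with $w\in W^I$, we may assume that $\lambda$ is dominant. The linear part of $\sigma$ fixes $\lambda$, and $\sigma_0\lambda$ is dominant. So both $\sigma_0$ and the Weyl part of $\mathbf b$ fix $\lambda$. Thus $\mathbf b$ maps to an element of the group $\mathbf N^\sharp$ of $M_{\rm ad}$. Also $\sigma$ stabilises an alcove for $M$. So §§3–5 apply to $(M,M')$, with the same groups $\mathbf U_{a,x}$ and with $\breve{\mathbf N}^M\subset\breve{\mathbf N}$.

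Let $p$ lie in the parahoric subgroup $M(F)_{y,0}$, and let $\mathbf p=\pi(\mathbf u)\mathbf n$ be a lift to $\mathbf P^M_y$. Both $p$ and $\pi(u)$ fix every point $y+t\lambda$, so $n$ does too. Hence $\mathbf p\in\mathbf P_{y+t\lambda}$ for all $t$. By (B4) for $M$, every $m\in M(F)$ therefore has a lift satisfying
$$\mathbf m\in\mathbf G^M_{y,x}\cap\mathbf G_{y+t'\lambda,\,x+t\lambda}\qquad\text{for all }t,t'.\tag{6.1}$$

Write $Q_{x+t\lambda}=U_t\,Q^M_x\,U^-_t$ as in (4.1). As $t\to\infty$, the groups $U_t$ exhaust $U(F)$ and the groups $U_t^-$ shrink to $1$. So for $w\in V$ and large $t$,
$$\varepsilon_{x+t\lambda}w=e_{U_t}\varepsilon^M_xw.$$
This vector has image $\varepsilon_x^M\bar w$ in the Jacquet module $V_U$. It vanishes for large $t$ exactly when that image does. Consequently
$$(V_U)^{Q_x^M}=\varinjlim_tV^{Q_{x+t\lambda}},$$
with transition maps $\varepsilon_{x+t'\lambda}$. In this description, $\varepsilon_y^Mm\varepsilon_x^M$ sends the class of $w$ to the class of $\varepsilon_{y+t'\lambda}mw$ for large $t'$.

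The maps $\kappa$ preserve the transition maps. By (6.1), they also preserve these operators. Finally $V_U\in\mathrm{Rep}^{\le s}_R(M(F))$, because $\mathcal B=M(F)U(F)\mathcal A$. We obtain a natural isomorphism $(V_U)'\cong(V')_{U'}$.

### Blocks

Let $R=\mathbb C$, and let $\Sigma$ contain a closed alcove. The element $u$ of Lemma 6.1 is then an idempotent, and $\mathrm{Rep}^{\le s}_{\mathbb C}$ consists of the representations $V$ generated by $uV$. A category of this form that is closed under subquotients is a finite product of Bernstein blocks [BK, §3]. Blocks are indecomposable, so the equivalence carries blocks onto blocks.

Consider a block $[M,\tau]$ in $\mathrm{Rep}_{\mathbb C}^{\le s}$. Choose an irreducible $V$ in it with a surjection $V_U\to\tau$. Then $\tau$ has depth at most $s$, and $V'_{U'}$ surjects onto $\tau'$. The representation $\tau'$ is irreducible, and its proper Jacquet modules vanish, so it is supercuspidal. Hence $V'$ lies in $[M',\tau']$. ∎

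## 7. Sharpness

**Proposition 7.1.** Let $\ell\ge1$ and $p>2\ell+2$. Take $G=\mathrm{SL}_2$, $E=F=\mathbb F_p((t))$ and $F'=\mathbb Q_p(p^{1/\ell})$, so that $\rho=\ell$. Let $x$ be a vertex and $\ell<r\le\ell+1$. Then no isomorphism between the integral Hecke algebras of $G(F)_{x,r}$ and $G'(F')_{x,r}$ preserves the double-coset bases.

*Proof.* The index $[QgQ:Q]$ extends to a ring homomorphism $\mathcal H_{\mathbb Z}(G(F),Q)\to\mathbb Z$. So the invertible basis elements form the group $N_{G(F)}(Q)/Q$. For $Q=G(F)_{x,r}$, this group is $\mathrm{SL}_2(\mathcal O/\mathfrak p^{\ell+1})$.

Over $F$, an element $g$ of $p$-power order satisfies $(g-1)^{2\ell+2}=0$, and hence $g^p=1$. Over $F'$, the matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has order $p^2$. So the two groups are not isomorphic. ∎

For wild $E/F$, the number $\rho$ is the exact limit imposed by the Galois side. Take $T=\mathrm{Res}_{E/F}\mathbb G_m$. Class field theory maps $I_F^\ell=I_E^{e\rho}$ onto $T(F)_\rho$. So a character of $T(F)$ has depth $<\rho$ if and only if its parameter is trivial on $I_F^\ell$, that is, if and only if Deligne's isomorphism transfers that parameter.

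## 8. Depth preservation for tori

Let $\chi$ be a character of a torus $T(F)$, with Langlands parameter $\phi$. In [Mi, §4], the depth of $\phi$ is defined as the supremum of the depths of $\hat f\circ\phi$, over all morphisms $f$ from induced tori to $T$. These depths are normalised to equal the depths of $\chi\circ f$. The supremum is asserted to equal the minimal congruent depth of $\chi$.

**Proposition 8.1.** There is a torus over $\mathbb Q_2$ with a character $\chi$ of minimal congruent depth at least $1/4$, such that $\chi\circ f=1$ for every such $f$.

*Proof.* Let $F=\mathbb Q_2$ and $E=\mathbb Q_2(\zeta_8)$. This extension is totally ramified, with group $\Delta=\langle\gamma_1,\gamma_2\rangle\cong(\mathbb Z/2)^2$. Let $T$ be its norm-one torus. Then $X_*(T)$ is the augmentation ideal $\mathfrak a\subset\mathbb Z[\Delta]$. Put $S=(\mathrm{Res}_{E/F}\mathbb G_m)^2$ and
$$f_0:S\to T,\qquad(y_1,y_2)\mapsto y_1^{\gamma_1-1}y_2^{\gamma_2-1}.$$

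For each subgroup $\Delta_1\subset\Delta$, every element of $\mathfrak a^{\Delta_1}$ is a $\Delta_1$-norm from $\mathfrak a$. So the surjection $X_*(S)\to\mathfrak a$ remains onto on $\Delta_1$-invariants. Hence every morphism from an induced torus to $T$ factors through $f_0$.

By Tate's theorem in local class field theory,
$$T(F)/f_0(S(F))=\hat H^{-1}(\Delta,E^\times)\cong\hat H^{-3}(\Delta,\mathbb Z)\cong\mathbb Z/2.$$
Let $\chi$ be the non-trivial character of this quotient. Then $\chi\circ f=1$ for every $f$.

The Kottwitz homomorphism maps $f_0(S(F))$ onto $\mathfrak a_\Delta$. So $T(F)=T(F)_0\,f_0(S(F))$, and $\chi$ is non-trivial on $T(F)_0$.

On the other hand, $T(K)_0=f_0(S(K)_0)$ and $S(K)_0=(\mathcal O_K^\times)^2S(K)_{1/4}$. The map $f_0$ kills $(\mathcal O_K^\times)^2$. By functoriality of the minimal congruent filtration, its terms of index $0$ and $1/4$ on $T$ coincide. So $\chi$ has depth at least $1/4$. ∎

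A valid formula, for the Moy–Prasad depth, comes from mapping $T$ into an induced torus instead. It follows formally from functoriality. For a homomorphism $\xi:W_E\to\hat T$, let $\mathrm{dep}(\xi)$ be the least $t\ge0$ with $\xi(I_E^{t+})=1$.

**Proposition 8.2.** Let $T$ be any $F$-torus, split by a finite Galois extension $E/F$ with ramification index $e$. The Moy–Prasad depth of $\chi$ equals
$$\frac1e\min\big\{\mathrm{dep}(\xi):\ \xi\in H^1(W_E,\hat T),\ \ \mathrm{cor}_{E/F}(\xi)=\phi\text{ in }H^1(I_F,\hat T)\big\}.$$

*Proof.* Under the Langlands correspondence for tori, restriction from $T(E)$ to $T(F)$ is corestriction. Characters trivial on $T(F)_0$ correspond to classes trivial on $I_F$ [Ha, §3.3.1]. So the $\xi$ in the formula are the parameters of the characters $\tilde\chi$ of $T(E)$ that extend $\chi|_{T(F)_0}$.

Index the filtration of $T(E)$ using $v$, and let $r>0$. By class field theory, $\xi$ is trivial on $I_E^{er}$ exactly when $\tilde\chi$ is trivial on $T(E)_r$. We have $T(F)_r=T(F)_0\cap T(E)_r$, and $\mathbb C^\times$ is divisible. So an extension $\tilde\chi$ trivial on $T(E)_r$ exists exactly when $\chi$ is trivial on $T(F)_r$. ∎
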